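# Continuation through energy-supercritical singularities of wave maps and nonlinear waves, without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kadar and Kehrberger showed that several singular solutions of wave equations exist up to a short piece of the Cauchy horizon of the singularity. Their theorem assumes conjectural estimates on the backward light cone and, for wave maps, corotational symmetry. In the energy-supercritical range we remove the symmetry and the need for a convergence rate, and we verify the remaining hypothesis from known results. For small perturbations we obtain the whole horizon. For two explicit self-similar solutions we also continue the perturbed solution through the singularity into its forward cone, uniquely within a perturbative class.

## 1. Introduction

Write $z=(t,x)\in\mathbb R^{1+d}$, $r=|x|$, $u=\frac{t-r}2$, $v=\frac{t+r}2$, $\partial=(\partial_t,\nabla)$, $\Box=-\partial_t^2+\Delta$ and $Q(f,g)=\partial^\alpha f\cdot\partial_\alpha g$. For $d\ge3$ we consider

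$$\Box\phi+\phi^p=0,\qquad p\in\mathbb N,\quad p>\tfrac{d+2}{d-2},\tag{NW}$$

$$\Box\phi+Q(\phi,\phi)\phi=0,\qquad \phi\in S^d\subset\mathbb R^{d+1}.\tag{WM}$$

Both equations are invariant under $\phi^\lambda(z)=\lambda^a\phi(\lambda z)$, where $a=\frac2{p-1}$ for (NW) and $a=0$ for (WM). Supercriticality means that
$$\kappa:=\tfrac{d-2}2-a>0.$$
We place the singularity at the origin. Its backward cone is $\mathcal C=\{r=-t,\ -1\le t<0\}$ and its Cauchy horizon is $\mathcal{CH}=\{t=r>0\}$. The main examples are

$$\phi_*=\frac{\big(-2\sqrt{d-2}\,tx,\ (d-2)t^2-r^2\big)}{(d-2)t^2+r^2},\qquad \phi_{**}=\frac{-4t}{t^2+r^2}.$$

The first is the wave map of Shatah, Turok–Spergel and Bizoń–Biernat. The second solves (NW) with $d=7$, $p=3$ [GS].

### Previous results

Kadar and Kehrberger [KK, Theorem 1.3] prove existence in $\{-1\le u<0,\ 0<v<v_1\}$ for small $v_1$, with a non-unique weak extension across a piece of $\mathcal{CH}$ away from the origin. They assume that many scale-invariant derivatives of the perturbation decay along $\mathcal C$, at a power rate in the supercritical cases. These assumptions are stated as conjectures. Among the supercritical cases, they verify them only for corotational wave maps with $d=3$, using [BDS]. Wave maps without symmetry are treated only in a sketch for a scalar model. They leave open the continuation past a supercritical singularity, and a selection criterion for it.

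Corotational stability of $\phi_*$ is known in regions that approach $\mathcal{CH}$ without reaching it [BDS, DO]. Without symmetry, stability inside the backward cone was proved by Donninger and Moscatelli [DM] for $\phi_*$, and in codimension one by Glogić and Schörkhuber [GS] for $\phi_{**}$. Bonk and Donninger [BD] and Sanwal, Schörkhuber and Wallauch [SSW] prove forward stability of self-similar solutions for corotational or radial data prescribed after the singularity.

### What is new

1. The exterior theorem holds without symmetry and without a convergence rate (Corollary 2).
2. For small perturbations it holds along the whole horizon (Theorem 1).
3. Low-order convergence inside the backward cone implies convergence of all derivatives at the same rate (Theorem 3). This proves [KK, Conjecture 1.1(b)], and also Conjecture 1.1(a) whenever the convergence is known in $C^1$. The exterior theorem becomes unconditional for the solutions of [DM] and [GS], and for Collot's Type II solutions [Co] (Theorem 5).
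4. Near $\phi_*$ and $\phi_{**}$ the solution continues through the singularity. The continuation conserves energy locally and is unique among those that stay close to the background.

Section 8 adds an elementary argument for the case excluded in [KK]. We do not treat the energy-critical equation (NW), for which, as [KK] note, the horizon exists by the local theory in the energy space.

We use the vector fields and null forms of Klainerman [Kl]. The damping of high derivatives in Section 3 appears in [MRRS, DM]. Eigenfunctions supported in the forward cone appear in [SSW] in the radial setting.

## 2. Statements

A **background** is a smooth solution $\phi_0$ on $\Gamma=\{|t|<(1+\delta_0)r\}$, for some $\delta_0>0$, that is homogeneous of degree $-a$. It is **complete** if it is given as such a solution on $\Gamma\cup\{t>0\}$.

We write the equation near $\phi_0$ as
$$\mathcal LV:=D^\alpha D_\alpha V+PV=\mathcal N(V),\qquad D_\alpha=\partial_\alpha+A_\alpha.\tag{1}$$
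For (NW), take $V=\phi-\phi_0$, $A=0$ and $P=p\phi_0^{p-1}$. Then $\mathcal N$ is a polynomial vanishing to second order at $V=0$.

For (WM), the domain of $\phi_0$ is contractible or homotopy equivalent to $S^{d-1}$, so $\phi_0$ is null-homotopic. Hence $\phi_0^*TS^d$ has a smooth orthonormal frame $e_1,\dots,e_d$, homogeneous of degree $0$. Put $\phi=\varrho\phi_0+V^be_b$ with $\varrho=\sqrt{1-|V|^2}$. The $e_b$-components of (WM) give (1), with

$$(A_\alpha)_{bc}=e_b\cdot\partial_\alpha e_c,\qquad P_{bc}=Q(\phi_0,\phi_0)\delta_{bc}-(e_b\cdot\partial^\alpha\phi_0)(e_c\cdot\partial_\alpha\phi_0),$$

$$\mathcal N(V)^b=-2e_b\cdot Q(\varrho,\phi_0)-Q(\phi-\phi_0,\phi+\phi_0)V^b.\tag{2}$$

In both cases the following holds.

**(H)** The $A_\alpha$ are smooth, real antisymmetric and homogeneous of degree $-1$, with $z^\alpha A_\alpha=0$. The matrix $P$ is smooth, real symmetric and homogeneous of degree $-2$.

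An **unstable mode** is a nonzero solution $t^\sigma f(x/t)$ of $\mathcal LV=0$ on $\{t>0\}$, where $\operatorname{Re}\sigma\ge-a$ and $f\in H^1(\mathbb R^d)$ is supported in the closed unit ball. A complete background without unstable modes is **forward stable**.

Let $Z$ range over the fields $x_i\partial_j-x_j\partial_i$, $t\partial_i+x_i\partial_t$ and $z^\alpha\partial_\alpha$. Put
$$\mathcal S=\{1\le t\le2,\ r\le5t\},\qquad \mathcal W=\mathcal S\cap\{|u|\le\tfrac14\}\cong[-\tfrac14,\tfrac14]_u\times M,$$
where $M=[1,2]_t\times S^{d-1}$. Define
$$\|f\|_{X^k}=\sum_{|I|\le k}\Big(\|Z^If\|_{H^1(\mathcal S)}+\|Z^If\|_{L^\infty_uH^1(M)}\Big),\qquad \|F\|_{Y^k}=\sum_{|I|\le k}\|Z^IF\|_{L^2(\mathcal S)},$$
$$[w]_m(z)=\sum_{i\le1,\ i+j\le m}|z|^{a+i+j}\,|\partial_t^i\nabla^jw(z)|.$$
A function $\mu:(0,\infty)\to(0,\infty)$ is **$\eta$-slow** if $\mu(\lambda)\le\max(\lambda/\lambda',\lambda'/\lambda)^\eta\mu(\lambda')$ for all $\lambda,\lambda'$. Constants are slow. Finally, let $\Sigma=\{t=-1,\ r\ge1\}$.

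**Theorem 1.** Let $\phi_0$ be a background and let $k\ge2d$. There are $m\in\mathbb N$ and $\epsilon,\eta,\delta,C>0$ such that the following holds. Let $\mu\le\epsilon$ be $\eta$-slow, and let $\phi$ be a smooth solution near $\mathcal C\cup\Sigma$ with
$$[\phi-\phi_0]_m(z)\le\mu(|z|)\quad\text{on }\mathcal C\cup\Sigma.\tag{3}$$
Set $\mathcal G=\{t\ge-1,\ t\ge-r\}\setminus\{0\}$ if $\phi_0$ is forward stable. Otherwise set $\mathcal G=\{t\ge-1,\ -r\le t<(1+\delta)r\}$.

(i) The function $\phi$ extends to a continuous $H^1_{\rm loc}$ solution on $\mathcal G$ that obeys the local energy conservation law. It is smooth for $t<r$ and of class $C^{k-d}$ off $\mathcal{CH}$. On $\mathcal G$,
$$|Z^I(\phi-\phi_0)(z)|\le C\mu(|z|)\,|z|^{-a},\qquad |I|\le k-d.$$

(ii) Suppose $\phi_0$ is forward stable. Then $\|(\phi-\phi_0)^\lambda\|_{X^k}\le C\mu(\lambda)$ for all $\lambda>0$. Moreover, let $\phi'$ be a solution on $\{0<t\le2\Lambda,\ r\le5t\}$ that equals $\phi$ for $t<r$. If $\|(\phi'-\phi_0)^\lambda\|_{X^k}\le C\epsilon$ for all $\lambda\le\Lambda$, then $\phi'=\phi$.

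**Corollary 2.** Let $\phi$ be a smooth solution near $\mathcal C$, and suppose that $[\phi-\phi_0]_{2m}(z)\to0$ as $z\to0$ along $\mathcal C$. Then $\phi$ extends to $\mathcal G\cap\{v<v_1\}$ for some $v_1>0$, with the regularity stated in (i). The estimates and the uniqueness in Theorem 1 hold near the origin, for some $\mu$ with $\mu(0+)=0$. Up to a constant factor, $\mu$ may be any $\eta$-slow majorant of $[\phi-\phi_0]_{2m}|_{\mathcal C}$ with $\mu(0+)=0$.

Next let $\mathcal K=\{r\le-t,\ -1\le t<0\}$ and $w=\phi-\phi_0$. With norms taken over the unit ball at time $-1$, define
$$\ell(\lambda)=\|w^\lambda\|_{L^{d(p-1)}}+\|\partial_tw^\lambda\|_{L^2}\ \text{ for (NW)},\qquad \ell(\lambda)=\|(w^\lambda,\partial w^\lambda)\|_{L^\infty}\ \text{ for (WM)}.$$
Also let $N_m(\lambda)=\sup_{r\le\lambda}[w]_m(-\lambda,x)$.

**Theorem 3.** Let $\phi$ and $\phi_0$ be smooth solutions on $\mathcal K$, with $\phi_0$ homogeneous of degree $-a$. Let $m\in\mathbb N$.

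(a) If $\ell(\lambda)\to0$ as $\lambda\to0$, then $N_m(\lambda)\to0$. If $\ell=O(\lambda^\beta)$ with $\beta>0$, then $N_m=O(\lambda^\beta)$.

(b) There are $m',\epsilon,C$, depending only on $m$ and $\phi_0$, such that $\sup\ell\le\epsilon$ implies $\sup N_m\le C(\sup\ell+N_{m'}(1))$.

**Proposition 4.** The solutions $\phi_*$, for every $d\ge3$, and $\phi_{**}$ are forward stable. So are their images under orthochronous Lorentz transformations and, for $\phi_*$, rotations of the target.

**Theorem 5.** Fix $k\ge2d$.

(a) Corollary 2 applies, with a forward stable background, to every blow-up solution of [DM, Theorem 1.1] and [GS, Theorem 1.1]. Each extends to a full spacetime neighbourhood of its blow-up point as a weak solution that conserves energy locally.

(b) Corollary 2 applies, with background $c\,r^{-a}$, to the smooth Type II solutions of [Co] constructed with a sufficiently large regularity parameter.

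(c) For each $d\ge3$ there are $m$ and $\epsilon>0$ with the following property. For all smooth wave map data at $t=-1$ with $\sup_x[\phi-\phi_*]_m(-1,x)\le\epsilon$, there are a point $z_0$ and a weak solution $\phi$ on $[-1,\infty)\times\mathbb R^d$ such that:

- the maximal smooth development of the data is exactly the complement of the closed forward cone $J^+(z_0)$;
- $\phi$ is continuous away from $z_0$, is $C^{k-d}$ in the interior of $J^+(z_0)$, and conserves energy locally;
- $|\phi(z_0+z)-\phi_0(z)|\lesssim|z|^{\eta'}$ as $z\to0$, where $\eta'>0$ and $\phi_0$ is an image of $\phi_*$ as in Proposition 4;
- the continuation into $J^+(z_0)$ is unique in the sense of Theorem 1(ii).

We use the classical local theory [Hö, Chapter 6]: local existence, uniqueness in domains of dependence, persistence of smoothness under a $C^1$ bound, and Cauchy stability. The last means the following. On a compact domain of dependence, for each $j$ there is $j'$ such that a small $C^{j'}$ perturbation of the data of a smooth solution produces a solution that is proportionally close in $C^j$.

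Applying Cauchy stability to a slight dilate of the data shows that a smooth solution on $\mathcal K$ extends to a neighbourhood of $\mathcal C$, provided its data extend smoothly beyond the unit ball.

## 3. From the backward cone to $t=r/2$

The difference $w=\phi-\phi_0$ solves
$$\Box w=B^\alpha\partial_\alpha w+Bw+\mathcal R(w),\tag{4}$$
where $\mathcal R$ is a polynomial in $(w,\partial w)$ vanishing to second order. All coefficients are smooth and homogeneous, and $w^\lambda$ also solves (4). Higher time derivatives can be read off from (4). So, when $[w]_m$ is bounded, it controls all scale-invariant spacetime derivatives of order at most $m$.

Let $\Omega$ be the unit ball or a shell $\{1\le r\le R\}$ with $R\le2$. For $\lambda=e^{-\tau}$, let $\|w\|_n$ be the norm of $(w^\lambda,\partial_tw^\lambda)(-1)$ in $H^n\times H^{n-1}(\Omega)$. Put
$$E(\tau)=\sum_{|J|=n}\|\partial\nabla^Jw^\lambda(-1)\|^2_{L^2(\Omega)},$$
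so that $\|w\|_{n+1}^2\le E+\|w\|_n^2$.

**Lemma 6.** We have
$$E'\le-(2n-C_0)E+C_n\|w\|_n^2+2\|\mathcal R(w^\lambda)(-1)\|_{H^n(\Omega)}^2+\Phi.$$
Here $\Phi=0$ for the ball, and $\Phi\le C_n\sup_{r=-t=\lambda}[w]_{n+1}^2$ for the shell. The constant $C_0$ is independent of $n$, and both constants are independent of $R$.

*Proof.* By scaling,
$$E=\lambda^{2(n-\kappa)}\sum_{|J|=n}\int_{\lambda\Omega}|\partial\nabla^Jw(-\lambda,x)|^2dx.$$
Differentiating the prefactor gives $-2(n-\kappa)E$. For the integral we use the energy identity. The outer boundary moves inward at speed at least $1$, so its contribution is nonpositive. The inner boundary contributes $\Phi$. The remaining term is at most $2\sum_J\|\partial_t\nabla^Jw^\lambda\|_{L^2}\|\nabla^J\Box w^\lambda\|_{L^2}$. By (4),
$$\|\nabla^J\Box w^\lambda\|_{L^2}\le C\|\partial\nabla^Jw^\lambda\|_{L^2}+C_n\|w\|_n+\|\nabla^J\mathcal R\|_{L^2},$$
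where $C$ depends only on the supremum of the $B^\alpha$. Young's inequality concludes the proof. ∎

**Proof of Theorem 3.** Let $\Omega$ be the ball. We claim that
$$\|\mathcal R\|_{H^n}\le C\,\ell\,\|w\|_{n+1},\tag{5}$$
with $C$ depending on $n$ and an upper bound for $\ell$. For (WM) this is the Moser product estimate. For (NW), the Hölder and Gagliardo–Nirenberg inequalities give, for $2\le j\le p$,
$$\|f^j\|_{H^n}\lesssim\|f\|_{L^{d(j-1)}}^{j-1}\|f\|_{W^{n,2d/(d-2)}}\lesssim\|f\|_{L^{d(p-1)}}^{j-1}\|f\|_{H^{n+1}},$$
which implies (5).

By interpolation, $\|w\|_n\le\theta\|w\|_{n+1}+C_{n,\theta}\,\ell$ for every $\theta>0$. So, while $\ell\le\epsilon_n$, Lemma 6 gives
$$E'\le-(2n-C_0-2)E+C_n\ell^2.$$
Choose $n>m+d$ with $2n-C_0-2>2\beta$, taking $\beta=1$ if no rate is given. Integrate from a large $\tau$ for (a), and from $\tau=0$ for (b). Sobolev embedding gives both statements. ∎

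**Proposition 7.** For each $j$ there are $m$ and $\epsilon$ with the following property. If (3) holds for a $\frac12$-slow $\mu\le\epsilon$, then $\phi$ extends smoothly to $\{t\ge-1,\ -r\le t\le r/2\}\setminus\{0\}$. On this set $[w]_j(z)\lesssim\mu(|z|)$.

*Proof.* **Step 1: a conical shell.** Fix $n>d$ with $2n\ge C_0+4$, large in terms of $j$, and let $m=n+1$. Write $\mu$ for $\mu(e^{-\tau})$. On the shell, integration in $r$ gives
$$\|f\|_{L^2(\Omega)}^2\lesssim\|f\|_{L^2(S^{d-1})}^2+(R-1)^2\|\partial_rf\|_{L^2(\Omega)}^2.$$
Together with (3), this yields $\|w\|_n^2\le C_n\mu^2+C_n(R-1)^2\|w\|_{n+1}^2$. Fix $R$ so close to $1$ that the term $C_n\|w\|_n^2$ in Lemma 6 is at most $E+C\mu^2$.

Since $H^n(\Omega)$ is an algebra, as long as $E$ and $\mu$ are small we obtain
$$E'\le-3E+C\mu^2+C(E+\mu^2)^2\le-2E+C\mu^2.$$
Also $E(0)\lesssim\mu(1)^2$. Because $\mu$ is $\frac12$-slow, integration gives $E(\tau)\lesssim\mu(e^{-\tau})^2$. This closes the bootstrap if $\epsilon$ is small.

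Near $\mathcal C$ the solution coincides with the given one, so it can be continued by solving Cauchy problems while its $C^1$ norm stays bounded. Hence it exists on $\{-1\le t<0,\ |t|\le r\le R|t|\}$, and there $[w]_{n-d}\lesssim\mu(|z|)$.

**Step 2: Cauchy stability at each scale.** Fix $R'\in(1,R)$. Smooth the corner of $\max(-1,-r/R')$ to obtain a function $\vartheta(r)$ with
$$\max(-1,-r/R')\le\vartheta\le\max(-1,-r/R),\qquad|\vartheta'|\le1/R'.$$
The hypersurface $\{t=\vartheta(r),\ r>0\}$ is uniformly spacelike. On and below it, the estimate is known from Step 1 and (3).

Suppose $\vartheta(r_0)\le t_0\le r_0/2$. A point in the causal past of $(t_0,x_0)$ with $t\ge\vartheta(r)$ satisfies
$$|x-x_0|\le r_0/2+r/R',\qquad -r/R'\le t\le r-r_0/2.$$
In particular $r\simeq r_0$. After rescaling by $r_0$, these domains lie in a fixed compact subset of $\Gamma$, and their initial hypersurfaces are uniformly spacelike with uniformly bounded derivatives. The rescaled data differ from those of $\phi_0$ by $O(\mu(r_0))$ in $C^{n-d}$. Cauchy stability gives existence and the estimate, with constants independent of $r_0$. The solutions agree on overlaps by uniqueness. ∎

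## 4. Excluding unstable modes

In this section and the next, $\mathcal L$ is any operator satisfying (H) on $\{t>0\}$. For $y$ in the open unit ball, put $s=|y|^2$ and $\omega=1-s$.

**Lemma 8.** Let $0<\gamma\le1$ satisfy $\nu_0:=2\kappa+1-2\gamma\ge0$. Let $h(s)>0$ be smooth on $[0,1)$, with $|h'|\lesssim h/\omega$. Set
$$G=-\frac{4s\omega h''+\big(2d\omega-4(1-\gamma)s\big)h'}{h},\qquad c_0=\frac{(d-2\gamma)^2-1}4+\gamma\nu_0+\frac{\nu_0^2}4.$$
If $P(1,y)<G+c_0$ throughout the open unit ball, then $\mathcal L$ has no unstable mode.

*Proof.* Suppose $t^\sigma f(x/t)$ is an unstable mode. By (H),
$$D_t\big(t^\sigma f(x/t)\big)=t^{\sigma-1}(\sigma-y\cdot D)f.$$
So $D_iD_if-(\sigma-1-y\cdot D)(\sigma-y\cdot D)f+Pf=0$. Put $g^{ij}=\delta^{ij}-y^iy^j$ and $\nu=2\sigma+d-1-2\gamma$. Then $\operatorname{Re}\nu\ge\nu_0$, and the equation becomes
$$\omega^\gamma D_i(\omega^{-\gamma}g^{ij}D_jf)+\nu\,y\cdot Df-\sigma(\sigma-1)f+Pf=0.\tag{6}$$

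By ellipticity, $f$ is smooth in the open ball. Since $f\in H_0^1$ of the ball, Hardy's inequality gives $f/\omega\in L^2$. Thus $\omega^{-1}(|Df||f|+|f|^2/\omega)$ is integrable. As $\omega^{-1}$ is not integrable in the radius, there are radii $\rho_n\uparrow1$ with
$$\int_{|y|=\rho_n}\big(|Df||f|+|f|^2/\omega\big)\to0.$$
All boundary terms below vanish along this sequence.

With the measure $d\mathfrak m=\omega^{-\gamma}dy$, define
$$I_D=\int g^{ij}\langle D_if,D_jf\rangle\,d\mathfrak m,\qquad I_P=\int\langle Pf,f\rangle\,d\mathfrak m,$$
$$I_0=\int|f|^2\,d\mathfrak m,\qquad I_1=\int\omega^{-1}|f|^2\,d\mathfrak m.$$
The last three are finite, and so is $\int|Df||f|\,d\mathfrak m$. Since $A$ is antisymmetric,
$$\operatorname{Re}\int\langle y\cdot Df,f\rangle\,d\mathfrak m=-\tfrac{d-2\gamma}2I_0-\gamma I_1.$$
Also $4\sigma(\sigma-1)=(\nu-d+2\gamma)^2-1$. Pairing (6) with $f$ therefore shows that $I_D$ is finite and that, for some real $\theta$,
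$$q+\nu(\gamma I_1+i\theta)+\tfrac{\nu^2}4I_0=0,\qquad q:=I_D-I_P+\tfrac{(d-2\gamma)^2-1}4I_0\in\mathbb R.$$

If $\nu=0$, then $\nu_0=0$ and $q=0$. Otherwise, divide by $\nu$ and take real parts. This forces $\operatorname{Re}\nu>0$ and
$$q=-\gamma\frac{|\nu|^2}{\operatorname{Re}\nu}I_1-\frac{|\nu|^2}4I_0.$$
Since $I_1\ge I_0$, in both cases $I_D+c_0I_0\le I_P$.

On the other hand, put $b=\nabla_y\log h$. Integration by parts gives
$$0\le\int g^{ij}\langle D_if-b_if,D_jf-b_jf\rangle\,d\mathfrak m=I_D-\int G|f|^2d\mathfrak m.$$
Hence $\int(G+c_0)|f|^2d\mathfrak m\le I_P$, contradicting the hypothesis. ∎

**Proof of Proposition 4.** We use $\gamma=1$. In all cases $\nu_0\ge0$ and $c_0\ge0$.

Write $\phi_*=(\frac xr\sin\theta,\cos\theta)$, where $\tan\frac\theta2=-\frac r{\sqrt{d-2}\,t}$. The eigenvalues of $P$ are
$$(d-1)\frac{\sin^2\theta}{r^2}\qquad\text{and}\qquad Q(\theta,\theta)+(d-2)\frac{\sin^2\theta}{r^2}.$$
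Since $Q(\theta,\theta)\le\theta_r^2=r^{-2}\sin^2\theta$, we obtain
$$P(1,y)\le\frac{4(d-1)(d-2)}{(d-2+s)^2}.$$

- For $d\ge4$, take $h=\omega$. Then $G=2d>6\ge P$.
- For $d=3$, take $h=\omega/(1+s)$. Then $G=\frac{12-4s}{(1+s)^2}>\frac8{(1+s)^2}\ge P$.

For $\phi_{**}$ we have $P(1,y)=48(1+s)^{-2}$, $\nu_0=2$ and $c_0=9$. Take $h=\omega/(1+s)^2$. Then
$$G=\frac{42-12s-6s^2}{(1+s)^2}=P-6,$$
so Lemma 8 applies again.

Finally, a mode is the same thing as a homogeneous solution of the linearised equation in $H^1_{\rm loc}(\mathbb R^{1+d}\setminus\{0\})$ supported in $\{r\le t\}$. This notion and the degree of homogeneity are independent of the frame and invariant under the stated symmetries. ∎

## 5. Estimates for $t>0$

**Lemma 9.** Let $k\ge2d$ and $j\in\{0,k\}$. The following bilinear maps are bounded:
$$X^k\cdot X^j\subset X^j,\qquad Q(X^k,X^j)\subset Y^j,\qquad X^k\cdot Y^j\subset Y^j,\qquad Y^k\cdot X^j\subset Y^j.$$
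Consequently, if the coefficients of $\mathcal N$ are smooth on $\mathcal S$ and $V,V'$ are small in $X^k$, then
$$\|\mathcal N(V)-\mathcal N(V')\|_{Y^j}\lesssim(\|V\|_{X^k}+\|V'\|_{X^k})\,\|V-V'\|_{X^j}.\tag{7}$$

*Proof.* On $\mathcal S\setminus\mathcal W$ the fields $Z$ span the tangent space uniformly. So there $X^d\subset W^{1,\infty}$ and $Y^d\subset L^\infty$.

On $\mathcal W$, let $\bar\partial$ denote the derivatives along $M$, namely $\partial_t+\partial_r$ and the rotations. These are smooth combinations of the fields $Z$, because
$$(t+r)(\partial_t+\partial_r)=z^\alpha\partial_\alpha+\sum_i\frac{x_i}r(t\partial_i+x_i\partial_t).$$
Also $[Z,\partial]$ is a constant combination of the $\partial$. Sobolev embedding on $M$ therefore gives
$$\|(f,\bar\partial f)\|_{L^\infty(\mathcal W)}+\|\partial f\|_{L^2_uL^\infty_M}\lesssim\|f\|_{X^d},\qquad\|F\|_{L^2_uL^\infty_M}\lesssim\|F\|_{Y^d}.$$
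The null form satisfies $|Q(f,g)|\lesssim|\partial f||\bar\partial g|+|\bar\partial f||\partial g|$. Using $L^\infty\cdot L^2\subset L^2$ and $L^2_uL^\infty_M\cdot L^\infty_uL^2_M\subset L^2$, we obtain all four bounds for $j=0$, even with $d$ in place of $k$.

For $j=k$, use the Leibniz rule and
$$ZQ(f,g)=Q(Zf,g)+Q(f,Zg)+c_ZQ(f,g),$$
where $c_Z$ is constant. In every resulting term, one factor carries at most $k/2\le k-d$ fields, so the previous case applies. These identities hold off $\mathcal{CH}$ by ordinary Sobolev regularity. They extend across $\mathcal{CH}$ because, for a cutoff $\chi$, the functions $Z\chi(u/\varepsilon)$ are bounded uniformly in $\varepsilon$ and tend to zero almost everywhere.

In particular $X^k$ is a Banach algebra, in which $\varrho-1$ is a convergent power series in $|V|^2$. Now (7) follows from (2), or from the polynomial form of $\mathcal N$ for (NW). ∎

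For functions on $\{t>0\}$, define
$$\|U\|_{X^k_\mu}=\sup_{\lambda>0}\frac{\|U^\lambda\|_{X^k}}{\mu(\lambda)},\qquad\|F\|_{Y^k_\mu}=\sup_{\lambda>0}\frac{\|\lambda^2F^\lambda\|_{Y^k}}{\mu(\lambda)}.$$

**Lemma 10.** Suppose $\mathcal L$ has no unstable mode. There is $\eta>0$ such that the following holds for functions supported in $\{r\le4t\}$.

(a) For every $k$ and every $\eta$-slow $\mu$, the operator $\mathcal L$ has a linear right inverse $\mathcal L^{-1}:Y^k_\mu\to X^k_\mu$, bounded uniformly in $\mu$.

(b) If $U$ is defined for $t\le2\Lambda$ and the left side below is finite, then
$$\sup_{\lambda\le\Lambda}\|U^\lambda\|_{X^0}\lesssim\sup_{\lambda\le\Lambda}\|\mathcal L(U^\lambda)\|_{Y^0}.$$

*Proof.* **Step 1: decay.** Let $\mathcal H=H^1_0(B_4)\times L^2(B_4)$, complexified, with squared norm $\sum_i\|D_if\|_{L^2}^2+\|g\|_{L^2}^2$, where the connection is evaluated at $t=1$. This is equivalent to the usual norm, by $|\nabla|f||\le|Df|$ and Poincaré's inequality.

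Given $\mathbf f\in\mathcal H$, solve $\mathcal LU=0$ with $(U,D_tU)(1)=\mathbf f$. The solution is supported in $\{r\le t+3\}\subset\{r\le4t\}$. Put
$$T(\tau)\mathbf f=(U^\lambda,D_tU^\lambda)(1),\qquad\lambda=e^\tau.$$
By homogeneity, $T$ is a strongly continuous semigroup on $\mathcal H$. Antisymmetry of $A$ gives
$$\frac12\frac d{dt}\sum_\alpha\|D_\alpha U\|_{L^2}^2=\operatorname{Re}\int\Big(\langle PU,D_tU\rangle+\sum_i\langle[D_t,D_i]U,D_iU\rangle\Big)dx.$$
Each $[D_t,D_i]$ is a multiplication operator. Hence
$$\|T(1)\mathbf f\|^2\le e^{-2\kappa}\|\mathbf f\|^2+C\|\mathbf f\|\,\|U\|_{L^2([1,e]\times\mathbb R^d)}.$$

The map $\mathbf f\mapsto U\in L^2([1,e]\times\mathbb R^d)$ is compact by Rellich's theorem. Since $\kappa>0$, it follows that $T(1)$ has norm less than $1$ on a closed subspace of finite codimension. So $T(1)$ is at distance less than $1$ from a compact operator, that is, $T$ is quasi-compact. A quasi-compact semigroup decays exponentially unless its generator has an eigenvalue $\zeta$ with $\operatorname{Re}\zeta\ge0$ [EN, Theorem V.3.7].

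Such an eigenvalue would give a solution $t^{\zeta-a}f(x/t)$ supported in $\{r\le t+3\}$ for all $t\ge1$. Letting $t\to\infty$ shows that $f$ is supported in the closed unit ball, so this would be an unstable mode. Therefore $\|T(\tau)\|\lesssim e^{-2\eta\tau}$ for some $\eta\in(0,\frac12]$.

**Step 2: the case $k=0$.** Put $F_\tau=\lambda^2F^\lambda(1,\cdot)$ with $\lambda=e^\tau$. Define $U=\mathcal L^{-1}F$ by Duhamel's formula
$$(U^\lambda,D_tU^\lambda)(1)=-\int_{-\infty}^\tau T(\tau-\tau')(0,F_{\tau'})\,d\tau'.\tag{8}$$
Split the integral into intervals of length $\log2$. Since $\mu$ is $\eta$-slow, the right side is $O(\mu(\lambda)\|F\|_{Y^0_\mu})$ in $\mathcal H$.

This bounds $U^\lambda$ in $H^1(\mathcal S)$, and the equation then bounds $\Box U^\lambda$ in $L^2(\mathcal S)$. The ordinary energy identity outside a cone $u=\text{const}$ bounds the flux $\|\bar\partial U^\lambda\|_{L^2(M)}$ uniformly in $u$. The trace theorem bounds $\|U^\lambda\|_{L^2(M)}$. This proves (a) for $k=0$.

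In (b), the norm of $(U^\lambda,D_tU^\lambda)(1)$ in $\mathcal H$ is bounded along some sequence $\lambda\to0$. Apply Duhamel's formula from those times and use the decay of $T$. This gives (8) with $F=\mathcal LU$, and the same estimates prove (b).

**Step 3: commutation.** Write $\mathcal L$ as $\Box$ plus a first-order operator, and recall that $[\Box,Z]$ is a constant multiple of $\Box$. It follows that
$$\mathcal LZ^IU=\sum_{|J|\le|I|}c_{IJ}Z^JF+\sum_{|J|<|I|}\mathcal L_{IJ}Z^JU,$$
where the $\mathcal L_{IJ}$ are smooth first-order operators, homogeneous of degree $-2$. The $Y^0_\mu$ norm of the last sum is bounded by a multiple of $\|U\|_{X_\mu^{|I|-1}}$.

If $F\in C_c^\infty(\{t>0\})$, then $U$ is smooth and vanishes for small $t$. So (8) applies to each $Z^IU$, and (a) follows by induction.

For general $F$, first multiply by $\chi(n^{-1}\log t)$, where $\chi$ is a cutoff equal to $1$ near $0$. Then convolve with a sufficiently concentrated mollifier $\rho_n$ supported in $\{r<t\}$. This preserves the support condition. The identity
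$$Z(F*\rho_n)=(ZF)*\rho_n+F*\operatorname{div}(\rho_nZ)$$
shows that the approximations are bounded in $Y^k_\mu$ by $C\|F\|_{Y^k_\mu}$. By (8), the corresponding solutions converge to $U$ in $H^1_{\rm loc}$. The estimate passes to the limit by weak lower semicontinuity. ∎

## 6. Proofs of Theorem 1 and Corollary 2

**Step 1: reduction to an operator without unstable modes.** If $\phi_0$ is forward stable, keep (1) unchanged.

Otherwise, choose a cutoff $\chi(r/t)\in[0,1]$ that equals $1$ for $r/t\ge1-\delta$ and $0$ for $r/t\le1-2\delta$. On $\{t>0\}$, replace $(A,P,\mathcal N)$ by $(\chi A,\chi P,\chi\mathcal N)$. For small $\delta$ these are well defined, (H) and (7) hold, and $\chi P(1,y)<1/(4\omega)$ in the unit ball.

Apply Lemma 8 with $\gamma=\frac12$ and $h=\omega^{1/4}$. Then $\nu_0=2\kappa>0$, $c_0>0$, and
$$G=\frac d2+\frac s{4\omega}\ge\frac1{4\omega}.$$
So the modified operator has no unstable mode. The modified equation agrees with (1) on $\{0<t<(1+\delta)r\}$.

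**Step 2: existence.** Apply Proposition 7 with $j=k+2$, and let $V_1$ be the resulting solution of (1) on $\{0<t\le r/2\}$. Choose a cutoff $\chi_1(t/r)$ equal to $1$ near $\{t\le r/4\}$ and to $0$ near $\{t\ge r/2\}$. Put $V_0=\chi_1V_1$. Then
$$\|V_0\|_{X^k_\mu}+\|\mathcal LV_0\|_{Y^k_\mu}\lesssim1.$$

We seek $V=V_0+U$, where $U$ is supported in $\{r\le4t\}$ and solves
$$U=\mathcal L^{-1}\big(\mathcal N(V_0+U)-\mathcal LV_0\big).$$
The expression in parentheses vanishes for $r>4t$, so Lemma 10 applies to it.

By (7), scale invariance and $\mu\le\epsilon$, the Lipschitz constant of $\mathcal N:X^k_\mu\to Y^k_\mu$ on a ball of fixed radius is $O(\epsilon)$. Also $\mathcal N(0)=0$. For small $\epsilon$, the contraction principle gives a solution with $\|V\|_{X^k_\mu}\lesssim1$. It equals $V_1$ for $r>4t$, so it joins the solution of Proposition 7.

**Step 3: properties.** By the equation, $\Box V\in L^2_{\rm loc}$. For bounded $V\in H^1_{\rm loc}$ with this property, mollification justifies the chain rule
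$$\Box F(V)=\partial_bF(V)\,\Box V^b+\partial_b\partial_cF(V)\,Q(V^b,V^c).$$
With Lemma 9, it gives $\Box\phi\in L^2_{\rm loc}$.

For (WM), equation (1) says that $\Box\phi+Q(\phi,\phi)\phi$ is parallel to $\phi_0$. This vector is also orthogonal to $\phi$, because $\Box|\phi|^2=0$. Since $\phi\cdot\phi_0>0$, it vanishes. Thus $\phi$ solves the original equation on $\mathcal G$.

Mollification also justifies multiplying the equation by $\partial_t\phi$, which gives local conservation of energy.

The pointwise bounds follow from Proposition 7 and the embeddings in the proof of Lemma 9. Those embeddings also give $\bar\partial V\in L^\infty$ and $\partial V\in L^2_uL^\infty_M$, so $\phi$ is continuous across $\mathcal{CH}$. Off $\mathcal{CH}$ we have $\phi\in H^{k+1}_{\rm loc}\subset C^{k-d}$. The past of a point with $0<t<r$ meets $\{t=0\}$ in a compact set avoiding the origin. So $\phi$ is smooth for $t<r$, by persistence of smoothness. This proves (i) and the estimate in (ii).

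**Step 4: uniqueness.** Let $V'$ correspond to $\phi'$. The difference $V-V'$ is supported in $\{r\le t\}$. Lemma 10(b), together with (7) for $j=0$, gives
$$\sup_{\lambda\le\Lambda}\|(V-V')^\lambda\|_{X^0}\le C'\epsilon\sup_{\lambda\le\Lambda}\|(V-V')^\lambda\|_{X^0}<\infty.$$
Hence $V=V'$ for small $\epsilon$. ∎

**Proof of Corollary 2.** An $\eta$-slow majorant with $\mu(0+)=0$ exists. For example, take
$$\mu(\lambda)=\min(\lambda,1)^\eta+\sup_{z\in\mathcal C}\,[w]_{2m}(z)\min\big(\lambda/|z|,\,|z|/\lambda\big)^\eta.$$

Choose $\lambda_0$ small. Let $g=(V,\partial_tV)(-1,\cdot)$ be the data of $\phi^{\lambda_0}$ near $r=1$, and let $g_m$ be their Taylor polynomial of order $m$ in $r$ at $r=1$. For a cutoff $\chi$ supported in $[-\frac12,\frac12]$ and equal to $1$ near $0$, set
$$\tilde g=\chi(r-1)\,g_m+\chi\Big(\frac{r-1}{\delta'}\Big)(g-g_m).$$
The first term is $O(\mu(\lambda_0))$ in $C^m\times C^{m-1}$. The second tends to zero in that space as $\delta'\to0$. Moreover $\tilde g=g$ near $r=1$.

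For small $\delta'$, the data $\tilde g$ on $\Sigma$ and the solution $\phi^{\lambda_0}$ near $\mathcal C$ therefore satisfy (3), with the $\eta$-slow function $C\mu(\lambda_0\min(\lambda,1))$. This function is at most $\epsilon$ if $\lambda_0$ is small.

Apply Theorem 1 and scale back. For small $v_1$, the result joins the original solution on $\{-1\le t\le-\lambda_0,\ 0\le v<v_1\}$. ∎

## 7. Proof of Theorem 5

We use three results from the literature, translated in time. In the first two, $z_0$ is the blow-up point and $w=\phi(z_0+\cdot)-\phi_0$.

**[DM, Theorem 1.1].** For each $d\ge3$ and each large $n$ there are $C,\beta>0$ with the following property. Smooth wave map data at $t=-1$ that are sufficiently close to those of $\phi_*$ in $H^n\times H^{n-1}(B_2)$ have a classical solution in the backward cone of a point $z_0$, and
$$\|(w^\lambda,\partial_tw^\lambda)(-1)\|_{H^n\times H^{n-1}(B_1)}\le C\lambda^\beta.\tag{9}$$
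Here $\phi_0$ is an image of $\phi_*$ as in Proposition 4. The point $z_0$ and the symmetry parameters lie in a small compact neighbourhood of zero.

**[GS, Theorem 1.1 and Proposition 1.2].** For $d=7$ and $p=3$, take a small smooth perturbation of the data of $\phi_{**}$. After a correction along one fixed smooth direction, the solution satisfies (9) with $n=3$, where $\phi_0$ is a Lorentz boost of $\phi_{**}$.

**[Co, Theorem 1.1, Section 2 and Proposition 3.2].** Let $d\ge11$, and let $p$ be odd and above the Joseph–Lundgren exponent. The ground state is $c\,r^{-a}+O(r^{-\gamma_1})$, where its tail exponent satisfies $\gamma_1-a>2$. Assume $d/2-\gamma_1\notin\mathbb N$. Put $s_c=d/2-a$ and $s_L=\lfloor d/2-\gamma_1\rfloor+1+L$, where $L$ is the large regularity parameter of the construction.

The solutions blow up at $t=0$ with a concentration scale $\xi(t)$, and $b=\xi(t)/|t|$ tends to zero like a positive power of $|t|$. They decompose as
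$$(\xi^a\phi,\ \xi^{a+1}\partial_t\phi)(t,\xi y)=(c|y|^{-a},0)+(q_0,q_1)+(\varepsilon_0,\varepsilon_1).$$
The pair $(q_0,q_1)$ consists of the soliton tail and the profile corrections. On $|y|\simeq1/b$ it satisfies $|\nabla^jq_i|\lesssim b^{\gamma_1+i+j}$. For some $s_1\in(s_c,d/2)$ and $\theta>1$,
$$\|\varepsilon\|_{\dot H^{s_1}\times\dot H^{s_1-1}}\lesssim b^{\theta(s_1-s_c)},\qquad\|\varepsilon\|_{\dot H^{s_L}\times\dot H^{s_L-1}}\lesssim b^L.$$

**Proof of (a).** In both cases (9) implies $\ell=O(\lambda^\beta)$. For [GS] this uses $H^3(B_1)\subset L^{14}$ in dimension seven.

The solutions are smooth on the closed cone minus its tip. Indeed, their data are smooth, and Lemma 6, (5) and Gronwall's inequality bound every Sobolev norm on compact time intervals. Now Theorem 3, Proposition 4 and Corollary 2 apply.

It remains to check the equations at the tip. The estimates just obtained give $|\phi|\lesssim|z|^{-a}$, and the integral of the energy density over $\{|z|\le\lambda\}$ is $O(\lambda^{2\kappa+1})$ in absolute value. Cut off a test function at scale $\lambda$. The resulting errors are $O(\lambda^{d-1-a})$ in the equation and $O(\lambda^{2\kappa})$ in the conservation law. Both tend to zero.

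**Proof of (b).** Take $\phi_0=c\,r^{-a}$. The data of $w^{|t|}$ at time $-1$ are
$$b^{-a-i}(q_i+\varepsilon_i)(x/b),\qquad i=0,1.$$
Near $r=1$, the terms $q_i$ contribute $O(b^{\gamma_1-a})$ together with their derivatives.

The rescaling multiplies the $\dot H^s\times\dot H^{s-1}$ norm of $\varepsilon$ by $b^{s_c-s}$. Since $\theta>1$ and $s_L-s_c<L$, both rescaled norms tend to zero. By Sobolev embedding, $[w]_{2m}\to0$ on $\mathcal C$ as soon as $s_L>2m+d/2$. So Corollary 2 applies.

**Proof of (c).** Normalise each solution from [DM] by a translation and a dilation so that its cone is $\mathcal K$. Let $\ell_*$ be the quantity $\ell$ for the difference between the normalised solution and $\phi_*$. We claim that, as $\epsilon\to0$,
$$z_0\to0,\qquad\phi_0\to\phi_*,\qquad\sup\ell_*\to0.$$

Take any sequence of data with $\epsilon\to0$. By (9), along a subsequence $z_0\to z_\infty$, $\phi_0\to\phi_\infty$, and the normalised solutions converge in $C^2_{\rm loc}(\mathcal K)$. Undoing the normalisation, the limit is a classical solution on the backward cone of $z_\infty$ minus its tip. It has the data of $\phi_*$ and satisfies (9).

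By uniqueness, the limit equals $\phi_*$ outside $J^+(0)$. Since $\phi_*$ is singular at $0$, the origin cannot be a point of that cone other than its tip. So the limit equals $\phi_*$ throughout. By (9) its gradient is unbounded at $z_\infty$, and therefore $z_\infty=0$. Homogeneity and (9) then give $\phi_\infty=\phi_*$ on $\mathcal K$, hence everywhere by analyticity. Finally, $\ell_*\to0$ locally uniformly in $\lambda>0$, while $\ell_*(\lambda)\le C\lambda^\beta+o(1)$. This proves the claim.

By Theorem 3(b), if $m$ is large and $\epsilon$ is small, the normalised solution satisfies (3) on $\mathcal C$, with background $\phi_*$ and a small constant $\mu$. It also satisfies (3) on $\Sigma$, because $z_0$ is small and $\phi_*$ is smooth and homogeneous off the origin. Theorem 1 gives the global solution and its uniqueness. The tip is treated as in (a).

The solution is smooth outside $J^+(z_0)$ and its gradient is unbounded at $z_0$. This identifies the maximal smooth development.

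Part (a) provides a local continuation that converges to $\phi_0$ at a power rate. Since $\phi_0$ is close to $\phi_*$, at small scales this continuation lies in the uniqueness class of Theorem 1(ii) for $\phi_*$. The two continuations therefore agree near $z_0$, which gives the stated asymptotics. ∎

## 8. The remaining corotational cases

For $K$-corotational maps in any dimension $d\ge2$, existence up to and across the horizon requires only finite energy. The equation is
$$\Box\psi=c\,r^{-2}\sin2\psi,\qquad c=\tfrac12K(K+d-2).$$

**Proposition 11.** Let $v_1>0$ be arbitrary. Prescribe continuous, locally $H^1$ data on $\mathcal C\cup\{u=-1,\ 0\le v\le v_1\}$, with finite energy flux. Then there is a unique continuous solution on $\{-1\le u<0,\ 0\le v\le v_1\}$. For every $v_0\in(0,v_1)$, its restriction to $v\ge v_0$ extends across $u=0$ as a weak solution.

*Proof.* The function $\Psi=r^{(d-1)/2}\psi$ satisfies an equation $\Psi_{uv}=F(r,\Psi)$. Here $F$ is globally Lipschitz in $\Psi$, locally uniformly in $r>0$. Picard iteration therefore solves the characteristic problem uniquely on every compact rectangle in $\{r>0\}$, and preserves $H^1$ regularity.

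Put $e=2c\,r^{-2}\sin^2\psi\ge0$. The energy identity, valid for $H^1$ data by approximation, is
$$\partial_v\big[r^{d-1}(\psi_u^2+e)\big]+\partial_u\big[r^{d-1}(\psi_v^2+e)\big]=0.$$
It shows that $\psi(\cdot,v_0)\in H^1(-1,0)$. Extend this function by a constant to $u\le v_0/2$, and solve again on $[-1,v_0/2]\times[v_0,v_1]$. ∎

This covers the solutions of Raphaël and Rodnianski [RR] with $K\ge2$, which are excluded from [KK, Theorem 1.3]. It also covers the supercritical Type II maps of [GIN], without any conjectural input.
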